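\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{i\partial\dbar}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Out}{Out}

\title{Aspherical K\"ahler Manifolds, Hyperbolic Groups, and Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that an aspherical compact K\"ahler manifold of complex dimension at least two with word-hyperbolic fundamental group is rigid. This applies to K\"ahler manifolds of negative sectional curvature, and settles the deformation form of a problem of Yau. The proof uses the Aubin-Yau equation in place of harmonic maps. Finally, we deduce that these manifolds are defined over number fields, and that only finitely many of them have a given dimension and bounded canonical volume.
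\end{abstract}

\tableofcontents

\section{Introduction}

A compact Riemann surface of negative curvature always has moduli. In higher dimensions one expects the opposite, and the model for this expectation is the following classical theorem.

\begin{theorem}[Siu]\label{Siu}
Let $X$ be a compact K\"ahler manifold of complex dimension at least two whose curvature tensor is strongly negative. Then every compact K\"ahler manifold homotopy equivalent to $X$ is biholomorphic or conjugate biholomorphic to $X$.
\end{theorem}

We call a compact complex manifold $X$ \emph{rigid} if, in every holomorphic family of compact complex manifolds having $X$ as a fiber, all nearby fibers are biholomorphic to $X$. Calabi and Vesentini \cite{CV60} showed that compact ball quotients of dimension at least two are rigid. Yau \cite{Yau77} obtained the conclusion of Theorem \ref{Siu} for two-dimensional ball quotients by means of K\"ahler-Einstein metrics, and Siu \cite{Siu80} proved the statement above by means of harmonic maps. In his list of problems \cite{Yau82}, Yau asked for a proof of rigidity assuming only that the \emph{sectional} curvature is negative. The problem has a deformation form, namely that $X$ is rigid, and a stronger global form, namely that its complex structure is unique. Zheng \cite{Zhe95} treated K\"ahler surfaces. To our knowledge, both forms have remained open in every dimension greater than two.

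The difficulty is that Siu's Bochner formula involves the curvature of complexified two-planes, whose sign does not follow from that of the sectional curvature. Harmonic maps are of even less help if the negatively curved metric is not the K\"ahler metric, or if negative curvature is only a property of the fundamental group.

Albanese and Di Cerbo \cite{AD23} found a way around harmonic maps in their work on complex structures on real-hyperbolic and extended graph $4$-manifolds. Their idea is that asphericity excludes rational curves, hence forces the canonical bundle to be ample, and that the metric supplied by the Aubin-Yau theorem can then be played against the topology. Our argument shares the ampleness step, and also uses the Aubin-Yau equation. Ampleness lets us extend a deformation to a projective manifold $Y$ fibered over a curve. We then solve the Aubin-Yau equation on an infinite cover of $Y$, with a volume form concentrated on a small ball, and play the resulting metrics against $L^2$ holomorphic forms supplied by the topology. The outcome is our \emph{main} result, which makes no assumption on curvature.

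\begin{theoremA}
An aspherical compact K\"ahler manifold of complex dimension at least two with word-hyperbolic fundamental group is rigid.
\end{theoremA}

In particular, a compact K\"ahler manifold of dimension at least two is rigid if it has negative sectional curvature, or if it is merely homotopy equivalent to a closed Riemannian manifold of negative sectional curvature. This settles the deformation form of Yau's problem in all dimensions. We do not prove the global form, but we do obtain the following finiteness statements.

\begin{corollaryB}
Let $n\geq 2$, and consider the $n$-dimensional manifolds $X$ of Theorem A up to biholomorphism.
\begin{enumerate}
\item[(i)] Each of them is projective and can be defined over a number field.
\item[(ii)] For every $V>0$, only finitely many satisfy $K_X^n\leq V$.
\item[(iii)] If $n\leq 3$, only finitely many have a given Euler characteristic. If $n=4$, only finitely many are diffeomorphic to a given smooth manifold.
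\end{enumerate}
\end{corollaryB}

Section \ref{2} contains the background we need, most of it due to Gromov \cite{Gro91}. The analytic argument is in Section \ref{3}, and Theorem A and Corollary B are proved in Section \ref{4}. The assumptions on the dimension, on asphericity, and on the group are all needed, see Remark \ref{necessary}.

\section{Aspherical K\"ahler Manifolds and Hyperbolic Groups}\label{2}

In this section, we record the basic properties of the manifolds in Theorem A. For $n\geq 2$, let $\cA_n$ be the class of connected, aspherical, compact K\"ahler manifolds of complex dimension $n$ with word-hyperbolic fundamental group. Given a word norm on a group, we write
\[
\ell(g)=\lim_{k\to\infty}\frac{|g^k|}{k}
\]
for the stable length. It is invariant under conjugation, and $\ell(g^k)=|k|\,\ell(g)$.

\begin{lemma}\label{group}
Let $X\in\cA_n$ and $\Gamma=\pi_1(X)$. Then $\Gamma$ is torsion-free, and every $g\neq 1$ has $\ell(g)>0$ and an infinite cyclic centralizer. Moreover, $\Gamma$ has no non-trivial normal cyclic subgroup, its center is trivial, and $\Out(\Gamma)$ is finite.
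\end{lemma}

\begin{proof}
As $X$ is a closed aspherical manifold, $\Gamma$ is torsion-free and $H_{2n}(\Gamma;\mathbb{Z})\neq 0$. In a hyperbolic group, an infinite cyclic subgroup is undistorted and has finite index in its centralizer \cite[Corollary III.$\Gamma$.3.10]{BH99}. A torsion-free virtually cyclic group is cyclic, so the assertions about $g$ follow. If $g\neq 1$ generated a normal subgroup, its centralizer would have index at most two, and $\Gamma$ would be cyclic. This is impossible, and in particular the center is trivial.

Suppose $\Out(\Gamma)$ is infinite. By the theorems of Paulin and Rips \cite{Pau91,BF95}, $\Gamma$ is then a non-trivial amalgam or an HNN extension over a subgroup $C$ which is trivial or infinite cyclic. The vertex groups have infinite index, so they are fundamental groups of open aspherical $2n$-manifolds and have no homology in degree $2n$. Since $n\geq 2$, we also have $H_{2n-1}(C;\mathbb{Z})=0$. The Mayer-Vietoris sequence gives $H_{2n}(\Gamma;\mathbb{Z})=0$, a contradiction.
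\end{proof}

The members of $\cA_n$ are K\"ahler hyperbolic in the sense of Gromov. We use the following results from \cite[Sections 0.2--0.4 and 2.5]{Gro91}.

\begin{theorem}[Gromov]\label{Gromov}
Let $X\in\cA_n$, with universal cover $\tX$.
\begin{enumerate}
\item[(i)] The lift to $\tX$ of any K\"ahler form is the differential of a bounded $1$-form.
\item[(ii)] There is a non-zero $L^2$ holomorphic $n$-form on $\tX$.
\item[(iii)] The canonical bundle $K_X$ is big.
\end{enumerate}
\end{theorem}

The next lemma is the higher-dimensional counterpart of the first step of \cite{AD23}. It can also be found in \cite{CY18}.

\begin{lemma}\label{ample}
Every $X\in\cA_n$ is projective, with ample canonical bundle.
\end{lemma}

\begin{proof}
Since $X$ is K\"ahler and carries a big line bundle, it is projective. Any map $\mathbb{CP}^1\to X$ is nullhomotopic, while a non-constant holomorphic one would have positive area. Hence $X$ has no rational curves. Write $K_X\sim_{\mathbb{Q}}A+D$ with $A$ ample and $D$ effective. For a small rational $\varepsilon>0$ the pair $(X,\varepsilon D)$ is klt, so $K_X+\varepsilon D$ is nef by the cone theorem. Therefore $(1+\varepsilon)K_X\sim_{\mathbb{Q}}(K_X+\varepsilon D)+\varepsilon A$ is ample.
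\end{proof}

We also need some standard $L^2$ Hodge theory, see \cite[Section 1]{Gro91}. Let $\tY$ be a Galois cover of a compact K\"ahler manifold, with group $\Gamma$ and with the lifted metric. A closed $L^2$ form on $\tY$ is the sum of an $L^2$ harmonic form and an $L^2$ limit of differentials of compactly supported forms. An $L^2$ harmonic form is closed, and its $(p,q)$-components are harmonic. An $L^2$ form of type $(p,0)$ is harmonic if and only if it is holomorphic. Finally, if $\alpha$ is $L^2$ and harmonic, interior elliptic estimates give
\begin{equation}\label{sum}
\sum_{\gamma\in\Gamma}\|\gamma^*\alpha\|^2_{C^1(K)}<\infty\qquad\text{for every compact }K\subset\tY.
\end{equation}

\section{The Aubin-Yau Equation and $L^2$ Holomorphic Forms}\label{3}

Throughout this section, $Y$ is a connected projective manifold of dimension $n+1$ with a K\"ahler form $\omega$, and $f:Y\to B$ is a surjective morphism to a smooth projective curve. We fix a connected Galois cover $\tY\to Y$ with group $\Gamma$. We write $Y_b=f^{-1}(b)$, we denote its preimage by $\tY_b$, and we use the same letter for a form and for its lift. We make the following assumption:
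\begin{equation}\label{H}
\text{for some regular value $b_0$ of $f$, the form $\omega|_{\tY_{b_0}}$ has a bounded primitive.}
\end{equation}

\begin{theorem}\label{dependent}
Under assumption \eqref{H}, any two $L^2$ holomorphic $n$-forms on $\tY$ are linearly dependent at every point.
\end{theorem}

For $1$-forms, statements of this kind go back to Gromov \cite{Gro89} and Arapura-Bressler-Ramachandran \cite{ABR92}. For forms of higher degree, the closest result we know is the $L^2$ vanishing theorem of Deng and Wang \cite{DW24}, which assumes that the fundamental group is linear. Our proof borrows from Demailly \cite{Dem93} the idea of concentrating the mass in a Monge-Amp\`ere equation. The comparison of a prescribed determinant with integrals of traces is in the spirit of \cite{Chi16}.

Write $\omega_\varphi=\omega+\ddbar\varphi$. The theorem of Aubin \cite{Aub76} and Yau \cite{Yau78} was extended by Cheng and Yau \cite[Theorem 4.4]{CY80} to complete K\"ahler manifolds of bounded geometry. On $\tY$ it reads as follows, uniqueness being a consequence of the Omori-Yau maximum principle.

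\begin{theorem}[Aubin, Yau, Cheng-Yau]\label{AY}
Let $\lambda>0$, and let $F$ be a smooth real function on $\tY$ with compact support. There is a unique smooth real function $\varphi$, bounded together with each of its covariant derivatives, such that $\omega_\varphi$ is a K\"ahler form uniformly equivalent to $\omega$ and
\[
\omega_\varphi^{n+1}=e^{\lambda\varphi+F}\omega^{n+1}.
\]
\end{theorem}

\begin{lemma}\label{decay}
The function $\varphi$ in Theorem \ref{AY} tends to zero at infinity. If $F\geq 0$, then $\varphi\leq 0$.
\end{lemma}

\begin{proof}
Let $\gamma_j$ be distinct elements of $\Gamma$. A subsequence of $\gamma_j^*\varphi$ converges smoothly on compact sets. The limit satisfies the same bounds as $\varphi$, and solves the equation with $F=0$. By uniqueness it vanishes. As $\Gamma$ acts cocompactly, this proves the first claim. If $\varphi$ is positive somewhere, it therefore attains a positive maximum. At that point $\omega_\varphi\leq\omega$, so $\lambda\varphi+F\leq 0$, which is impossible if $F\geq 0$.
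\end{proof}

The following inequality will be applied on the fibers. Its first step is the familiar use of a bounded primitive, as in \cite{Gro91}, and the iteration is similar to the one in \cite{Blo93}.

\begin{lemma}\label{Poincare}
Let $(Z,\omega)$ be a K\"ahler manifold of dimension $n$. Suppose $\omega=d\eta$, where $\eta$ is real and $i\eta^{1,0}\wedge\eta^{0,1}\leq\Lambda\omega$ for a constant $\Lambda$. Let $\varphi$ be a smooth function such that $\omega_\varphi>0$ and $u=\max(-\varphi-1,0)$ has compact support. Then
\[
\int_Z u^{n+1}\omega^n\leq C(n,\Lambda)\int_Z i\partial u\wedge\dbar u\wedge\omega_\varphi^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $T_j=\omega^j\wedge\omega_\varphi^{n-1-j}$ for $0\leq j\leq n-1$, and let $v$ be a real Lipschitz function with compact support. Since $T_j$ is closed and positive, Stokes' theorem and the Cauchy-Schwarz inequality give
\begin{align*}
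\int_Z v^2\omega\wedge T_j&=-4\,\mathrm{Re}\int_Z v\,\partial v\wedge\eta^{0,1}\wedge T_j\\
&\leq 4\Big(\int_Z i\partial v\wedge\dbar v\wedge T_j\Big)^{1/2}\Big(\Lambda\int_Z v^2\omega\wedge T_j\Big)^{1/2}.
\end{align*}
That is,
\begin{equation}\label{linear}
\int_Z v^2\omega\wedge T_j\leq 16\Lambda\int_Z i\partial v\wedge\dbar v\wedge T_j.
\end{equation}
Set $a_j=\int_Z u^{j+1}\omega^j\wedge\omega_\varphi^{n-j}$. Taking $v=u$ and $j=0$ in \eqref{linear}, we get
\[
a_1\leq 16\Lambda\int_Z i\partial u\wedge\dbar u\wedge\omega_\varphi^{n-1}.
\]
Now let $1\leq j\leq n-1$. We have $\omega_\varphi\geq\ddbar\varphi$, and $d\varphi=-du$ where $u>0$. Hence
\[
a_j\geq\int_Z u^{j+1}\,\ddbar\varphi\wedge T_j=(j+1)\int_Z u^j\,i\partial u\wedge\dbar u\wedge T_j\geq\frac{j+1}{4\Lambda(j+2)^2}\,a_{j+1},
\]
where the last step is \eqref{linear} with $v=u^{(j+2)/2}$. Thus $a_n\leq C(n,\Lambda)\,a_1$, and the lemma follows.
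\end{proof}

\begin{proof}[Proof of Theorem \ref{dependent}]
Let $\Delta$ be a small closed disc around $b_0$ consisting of regular values, and trivialize $f$ smoothly over $\Delta$. The forms $\omega|_{Y_b}$ become a compact smooth family of cohomologous K\"ahler forms on a fixed compact manifold. They differ from $\omega|_{Y_{b_0}}$ by differentials of uniformly bounded forms, and the corresponding metrics are uniformly equivalent. By \eqref{H}, the hypothesis of Lemma \ref{Poincare} holds on $\tY_b$ for all $b\in\Delta$, with a single constant $\Lambda$. Fix also an area form $\omega_B$ on $B$ with $f^*\omega_B\leq\omega$.

Suppose that $\beta_1$ and $\beta_2$ are $L^2$ holomorphic $n$-forms which are independent at some point. They are then independent on a dense open set. Choose a relatively compact coordinate ball $U\subset\tY$, lying over $\Delta$, such that they are independent on $\overline{U}$. Let $0\leq\theta\leq1$ be a smooth function with compact support in $U$ and equal to $1$ on a smaller ball $U'$. For each $k\geq 1$, Theorem \ref{AY} provides a solution $\varphi=\varphi_k$ of
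\begin{equation}\label{MA}
\omega_\varphi^{n+1}=e^{\varphi/k}(1+k\theta)\,\omega^{n+1}.
\end{equation}
Let $0<\lambda_1\leq\dots\leq\lambda_{n+1}$ be the eigenvalues of $\omega_\varphi$ with respect to $\omega$. We will bound $\lambda_{n+1}$ using the fibers, and $\lambda_2$ using the two forms. In what follows, $C$ and $c$ denote positive constants independent of $k$, and functions are integrated with respect to $\omega^{n+1}$.

By Lemma \ref{decay}, we have $\varphi\leq 0$, and $u=\max(-\varphi-1,0)$ has compact support. Equation \eqref{MA} and integration by parts give
\[
k\int_U u\;\geq\;\int_{\tY}u\,(\omega_\varphi^{n+1}-\omega^{n+1})\;=\;\sum_{j=0}^{n}\int_{\tY}i\partial u\wedge\dbar u\wedge\omega_\varphi^j\wedge\omega^{n-j}.
\]
All the integrands in the sum are non-negative. We keep only the term with $j=n-1$, replace its factor $\omega$ by $f^*\omega_B$, and apply Lemma \ref{Poincare} on each fiber over $\Delta$:
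\begin{align*}
k\int_U u&\geq\int_\Delta\Big(\int_{\tY_b}i\partial u\wedge\dbar u\wedge\omega_\varphi^{n-1}\Big)\omega_B\\
&\geq c\int_\Delta\Big(\int_{\tY_b}u^{n+1}\omega^n\Big)\omega_B\;\geq\;c\int_U u^{n+1}\;\geq\;c\Big(\int_U u\Big)^{n+1}.
\end{align*}
Since $|\varphi|\leq u+1$, it follows that
\begin{equation}\label{L1}
\int_U|\varphi|\leq Ck^{1/n}.
\end{equation}
Consequently,
\begin{equation}\label{largest}
\int_{U'}\lambda_{n+1}\leq C\int_U\theta\,\omega_\varphi\wedge\omega^n=C\int_U\big(\theta\,\omega+\varphi\,\ddbar\theta\big)\wedge\omega^n\leq Ck^{1/n}.
\end{equation}

Next, consider the positive $(n,n)$-form
\[
\Theta=i^{n^2}\big(\beta_1\wedge\overline{\beta_1}+\beta_2\wedge\overline{\beta_2}\big).
\]
It is closed and integrable. For each fixed $k$, the forms $\dbar\varphi$ and $\ddbar\varphi$ are bounded, so $\dbar\varphi\wedge\Theta$ and its differential are integrable. Stokes' theorem holds for such forms on a complete manifold, and so
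\[
\int_{\tY}\omega_\varphi\wedge\Theta=\int_{\tY}\omega\wedge\Theta.
\]
The right hand side does not depend on $k$. On $\overline{U}$, write $\beta_j$ as the contraction of $dz_1\wedge\dots\wedge dz_{n+1}$ with a vector field $v_j$. There, $\omega_\varphi\wedge\Theta$ is a fixed positive multiple of $|v_1|^2_{\omega_\varphi}+|v_2|^2_{\omega_\varphi}$ times the Euclidean volume form. As $v_1$ and $v_2$ are independent on $\overline{U}$, the min-max principle shows that this function is at least $c\lambda_2$. Hence
\begin{equation}\label{smallest}
\int_{U'}\lambda_2\leq C.
\end{equation}

Finally, on $U'$ equation \eqref{MA} gives $ke^{\varphi/k}\leq\lambda_1\cdots\lambda_{n+1}\leq\lambda_2^2\,\lambda_{n+1}^{n-1}$. Taking $(n+1)$-st roots and using H\"older's inequality, we find
\[
k\Big(\int_{U'}e^{\varphi/(k(n+1))}\Big)^{n+1}\leq\Big(\int_{U'}\lambda_2\Big)^2\Big(\int_{U'}\lambda_{n+1}\Big)^{n-1}.
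\]
By \eqref{L1} and Jensen's inequality, the integral on the left is at least $c$. Together with \eqref{largest} and \eqref{smallest}, this yields $k\leq Ck^{(n-1)/n}$, which is false for large $k$.
\end{proof}

Applying Theorem \ref{dependent} to the translates of a single form, we obtain compact subvarieties of $\tY$. The compactness argument follows Gromov's study of $L^2$ linear systems in \cite[Section 3]{Gro91}.

\begin{lemma}\label{compact}
Assume \eqref{H}, and let $\beta$ be an $L^2$ holomorphic $n$-form on $\tY$. Every point $x$ with $\beta(x)\neq 0$ lies on a compact irreducible analytic subset of $\tY$ of positive dimension.
\end{lemma}

\begin{proof}
By Theorem \ref{dependent}, on the set where $\beta\neq 0$ we have $\gamma^*\beta=g_\gamma\beta$ with $g_\gamma$ holomorphic. Both forms are closed, so $dg_\gamma\wedge\beta=0$. This says that $g_\gamma$ is constant along the leaves of the line field $\ker\beta$. Let $L$ be a small disc through $x$ in such a leaf.

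The local coefficients of all the forms $\gamma^*\beta$ generate a coherent ideal sheaf on $\tY$. It is $\Gamma$-invariant, so it comes from $Y$. Choose a modification $\mu:Y'\to Y$, with $Y'$ smooth, which is an isomorphism away from the zeros of this ideal and which transforms it into $\mathcal{O}(-E)$, where $E$ has normal crossing support. Let $\tY'$ be the induced cover. Then $\beta$ defines a section $s$ of the lift of the vector bundle $(\mu^*\Omega^n_Y)(-E)$, and the sections $\gamma^*s$ have no common zero. Fix a Hermitian metric on this bundle over $Y'$. Division by a local equation of $E$ is continuous by the Cauchy estimates, so \eqref{sum} implies
\[
\sum_{\gamma\in\Gamma}\sup_K|\gamma^*s|^2<\infty\qquad\text{for every compact }K\subset\tY'.
\]
Therefore $|s|$ tends to zero at infinity. The function $\sum_\gamma|\gamma^*s|^2$ is continuous, positive and $\Gamma$-invariant, so it is bounded below by some $c>0$.

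Now consider the closed analytic set
\[
Z=\{y\in\tY' : (\gamma^*s)(y)=g_\gamma(x)\,s(y)\text{ for all }\gamma\in\Gamma\}.
\]
The number $a=\sum_\gamma|g_\gamma(x)|^2$ is finite, and on $Z$ we have $a|s|^2\geq c$. Hence $Z$ is compact. Its image in $\tY$ is a compact analytic set containing $L$, and we take an irreducible component which contains $L$.
\end{proof}

\section{Families over Curves and Rigidity}\label{4}

In this section, we prove Theorem A. Let $f:Y^\circ\to B^\circ$ be a smooth projective morphism onto a smooth connected affine curve, with fibers in $\cA_n$. Fix a fiber $X$, and let $\Gamma=\pi_1(X)$. We first show that $X$ is a retract of a compactification of the family. We make no assumption on the singular fibers.

\begin{lemma}\label{retract}
After replacing $B^\circ$ by a finite \'etale cover, there are a smooth projective compactification $f:Y\to B$ of the family and a $C^\infty$ map $r:Y\to X$ which is the identity on $X$.
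\end{lemma}

\begin{proof}
Since $B^\circ$ is aspherical, we have an exact sequence
\[
1\to\Gamma\to\pi_1(Y^\circ)\to\pi_1(B^\circ)\to 1.
\]
By Lemma \ref{group}, after a finite \'etale base change the monodromy $\pi_1(B^\circ)\to\Out(\Gamma)$ is trivial. As $\Gamma$ has no center, conjugation then defines a homomorphism
\[
\rho:\pi_1(Y^\circ)\to\mathrm{Inn}(\Gamma)=\Gamma
\]
which is the identity on $\Gamma$. Choose a smooth projective compactification $f:Y\to B$ such that $D=Y\setminus Y^\circ=f^{-1}(B\setminus B^\circ)$ has simple normal crossings. We claim that $\rho$ kills the meridian of every component of $D$.

Let $\Sigma\subset Y$ be a smooth surface cut out by $n-1$ general very ample divisors, so that it is transverse to the strata of $D$ and meets every component of $D$. By the Lefschetz hyperplane theorem, the general fiber of $\Sigma\to B$ is a connected curve whose fundamental group maps onto $\Gamma$. Fix $b\in B\setminus B^\circ$, and write the fiber of $\Sigma$ over $b$ as $\sum m_iC_i$, with $m_i>0$. This fiber is connected, and the $C_i$ are smooth curves meeting transversally. It suffices to prove that $\rho$ kills the meridian $\mu_i$ of each $C_i$.

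Let $M\subset\Sigma$ be the preimage of a small circle around $b$. Since $M$ contains a general fiber, $\rho$ maps $\pi_1(M)$ onto $\Gamma$. We use the plumbing description of $M$, as in \cite{Mum61}. It is a union of pieces $M_i$ glued along tori, one for each node of the fiber, where $M_i$ is an oriented circle bundle over $C_i$ with discs around the nodes removed. The fiber $\mu_i$ is central in $\pi_1(M_i)$. The torus at a point of $C_i\cap C_j$ carries both $\mu_i$ and a meridian of $C_j$. In $H_1(M_i;\mathbb{Z})$, the sum of these neighboring meridians, over all nodes on $C_i$, equals $-C_i^2\,\mu_i$.

Set $\ell_i=\ell(\rho(\mu_i))\geq 0$. If $\ell_i>0$, then $\rho(\pi_1(M_i))$ lies in the centralizer of $\rho(\mu_i)$. This is an infinite cyclic group, on which $\ell$ is a norm. The relation in $H_1(M_i;\mathbb{Z})$ and the triangle inequality then give
\[
\sum_j\ell_j\,C_j\cdot C_i\geq 0.
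\]
If $\ell_i=0$, the same inequality is obvious. Multiplying by $m_i$ and summing over $i$ gives zero, so equality holds for every $i$. In particular, if $\ell_i=0$, then $\ell_j=0$ whenever $C_j$ meets $C_i$. By connectedness, either all the $\ell_i$ vanish, or none of them does.

Suppose none of them does. To each lift of a piece $M_i$ to the universal cover of $M$, assign the unique maximal cyclic subgroup of $\Gamma$ containing the image of its stabilizer. This assignment is equivariant. The subgroups assigned to adjacent lifts share a non-trivial element, namely the image of a meridian, so they coincide. Thus a single infinite cyclic subgroup is assigned to all lifts, and it is normalized by $\rho(\pi_1(M))=\Gamma$. This contradicts Lemma \ref{group}. Hence all the $\ell_i$ vanish, which proves the claim.

It follows that $\rho$ factors through $\pi_1(Y)$. Since $X$ is aspherical, $\rho$ is induced by a map $r:Y\to X$ whose restriction to $X$ is homotopic to the identity. By homotopy extension and smoothing, we can take $r$ to be $C^\infty$ and equal to the identity on $X$.
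\end{proof}

Let $\tY\to Y$ be the Galois cover with group $\Gamma$ defined by $\rho=r_*$. The preimage of $X$ is its universal cover $\tX$, so assumption \eqref{H} holds by Theorem \ref{Gromov}(i). The next lemma is an $L^2$ variant of the argument behind Deligne's theorem of the fixed part \cite[Section 4.1]{Del71}.

\begin{lemma}\label{form}
There is a non-zero $L^2$ holomorphic $n$-form on $\tY$.
\end{lemma}

\begin{proof}
By Theorem \ref{Gromov}(ii), there is a non-zero $L^2$ holomorphic $n$-form $h$ on $\tX$. Lift $r$ to a $\Gamma$-equivariant retraction $\tilde r:\tY\to\tX$, and set $\xi=\tilde r^*h$. This form is closed. It satisfies \eqref{sum} because $h$ does, and in particular it is $L^2$. Let $\alpha$ be its harmonic part.

Let $\omega_B$ be an area form on $B$ of total area one. For an $L^2$ form $\sigma$ of degree $n$, define
\[
I(\sigma)=\int_{\tY}\sigma\wedge\overline{\xi}\wedge f^*\omega_B.
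\]
This functional is continuous, and it vanishes on differentials of compactly supported forms. Hence $I(\alpha)=I(\xi)$. If $\sigma$ is closed and satisfies \eqref{sum}, the series $\sum_\gamma\gamma^*(\sigma\wedge\overline{\xi})$ converges in $C^1$ to a closed $2n$-form on $Y$. This form has the same integral over all smooth fibers of $f$, so $I(\sigma)=\int_{\tX}\sigma\wedge\overline{h}$. We apply this to $\alpha$ and to $\xi$. Since $\overline{h}$ has type $(0,n)$, we obtain
\[
\int_{\tX}\alpha^{n,0}\wedge\overline{h}=I(\alpha)=I(\xi)=\int_{\tX}h\wedge\overline{h}\neq 0.
\]
Thus $\alpha^{n,0}$ is non-zero. It is $L^2$ and harmonic, hence holomorphic.
\end{proof}

We will combine this with the $\Gamma$-reduction, or Shafarevich map, of Campana \cite{Cam94} and Koll\'ar \cite{Kol93}.

\begin{theorem}[Campana, Koll\'ar]\label{CK}
Let $Y$ be a projective manifold, and let $\rho:\pi_1(Y)\to\Gamma$ be a surjective homomorphism. There is a dominant, almost holomorphic map $p:Y\dashrightarrow S$ with connected fibers to a projective manifold, with the following property. An irreducible subvariety through a very general point of $Y$ lies in a fiber of $p$ if and only if the fundamental group of its normalization has finite image in $\Gamma$.
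\end{theorem}

We can now show that the family is constant.

\begin{theorem}\label{isotrivial}
If the fibers of a smooth projective morphism onto a smooth connected algebraic curve belong to $\cA_n$, then they are all isomorphic.
\end{theorem}

\begin{proof}
By Lemma \ref{ample}, the fibers are canonically polarized. Canonically polarized manifolds with a given Hilbert polynomial have a quasi-projective coarse moduli space \cite[Theorem 1.11]{Vie95}. It is therefore enough to show that general fibers are isomorphic. We may then shrink the base and pass to a finite cover, and so we have $f:Y\to B$ and $r:Y\to X$ as in Lemma \ref{retract}.

By Lemmas \ref{form} and \ref{compact}, every point of a dense open subset of $\tY$ lies on a compact irreducible subvariety of positive dimension. Such a subvariety has finite stabilizer in $\Gamma$, so its image in $Y$ satisfies the condition in Theorem \ref{CK}. Hence $\dim S\leq n$. Let $Y'\to Y$ be a smooth projective modification on which $p$ is a morphism. We keep the letters $p$, $r$ and $\rho$ for the induced maps on $Y'$ and on $\pi_1(Y')=\pi_1(Y)$.

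We claim that $\rho$ factors through $p_*:\pi_1(Y')\to\pi_1(S)$. Let $S^\circ\subset S$ be a dense Zariski open set over which $p$ is smooth. The fundamental group of a fiber over $S^\circ$ has finite image in the torsion-free group $\Gamma$, so this image is trivial. Thus $\rho$ induces a homomorphism $\sigma:\pi_1(S^\circ)\to\Gamma$. Let $\mu$ be a meridian of a prime divisor $E\subset S\setminus S^\circ$. Some component of $p^*E$ dominates $E$, say with multiplicity $e\geq 1$. A meridian of that component is trivial in $\pi_1(Y')$ and maps to a conjugate of $\mu^e$. Hence $\sigma(\mu)^e=1$, and so $\sigma(\mu)=1$. Therefore $\sigma$ descends to $\pi_1(S)$, which proves the claim.

Since $X$ is aspherical, there is a continuous map $q:S\to X$ such that $r$ is homotopic to $q\circ p$. For general $b$, the fiber $Y'_b$ is smooth and birational to $Y_b$. As $Y_b$ is homologous to $X$ in $Y$, we have
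\[
q_*p_*[Y'_b]=r_*[Y'_b]=[X]\in H_{2n}(X;\mathbb{Z}).
\]
It follows that $\dim S=n$, and that $p:Y'_b\to S$ has degree one. So the general fibers of $f$ are all birational to $S$, and hence to each other. Each of them is isomorphic to the Proj of its canonical ring, which is a birational invariant, so they are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $X\in\cA_n$. By Lemma \ref{ample}, we can choose $m$ such that $K_X^m$ is very ample and has no higher cohomology. Embed $X$ in $\mathbb{CP}^N$ by this line bundle. In the Hilbert scheme of $\mathbb{CP}^N$, consider the open set parametrizing smooth subvarieties, and let $H$ be its connected component containing $[X]$. By Ehresmann's theorem, the manifolds parametrized by $H$ are diffeomorphic to $X$, so they belong to $\cA_n$. Any two points of the quasi-projective scheme $H$ are joined by a chain of irreducible curves. Applying Theorem \ref{isotrivial} to the normalizations of these curves, we see that every manifold parametrized by $H$ is isomorphic to $X$.

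Now consider a holomorphic family having $X$ as a fiber. The sections of $K_X^m$ extend to the nearby fibers and embed them in $\mathbb{CP}^N$, as a flat family. These fibers are therefore parametrized by points of $H$, and so they are biholomorphic to $X$.
\end{proof}

\begin{proof}[Proof of Corollary B]
The scheme $H$ above is defined over $\overline{\mathbb{Q}}$, so it has a $\overline{\mathbb{Q}}$-point. This proves (i).

By \cite{KM83} and Matsusaka's big theorem, the canonically polarized $n$-folds with $K_X^n\leq V$ have finitely many Hilbert polynomials, and a single value of $m$ works for all of them. Hence only finitely many components $H$ occur, and each contains a single isomorphism class. This proves (ii).

For (iii), we bound $K_X^n$ using the inequality
\[
nK_X^n\leq 2(n+1)\,c_2\cdot K_X^{n-2},
\]
which Yau \cite{Yau77} deduced from the existence of a K\"ahler-Einstein metric. If $n=2$, it reads $K_X^2\leq 3\chi(X)$. If $n=3$, it reads $K_X^3\leq-64\chi(\mathcal{O}_X)$. The numbers $(-1)^p\chi(\Omega^p_X)$ all have the same sign \cite[Theorem 0.4.A]{Gro91} and add up to $\chi(X)$, so $|\chi(\mathcal{O}_X)|\leq|\chi(X)|$. Finally, let $n=4$ and fix the underlying smooth manifold. The numbers $c_4$ and $c_1c_3$ are determined by the Hodge numbers \cite{LW90}, so they are bounded. The Pontryagin numbers
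\[
p_2=c_2^2-2c_1c_3+2c_4,\qquad p_1^2=c_1^4-4c_1^2c_2+4c_2^2
\]
are fixed up to sign. Hence $4c_1^2c_2-c_1^4$ is bounded, and by Yau's inequality it is at least $\frac{3}{5}K_X^4$.
\end{proof}

We end with two remarks on the scope of Theorem A.

\begin{remark}\label{necessary}
Theorem A fails for curves of genus at least two, where $\Out(\Gamma)$ is infinite. Products of such curves show that hyperbolicity of the group cannot be dropped. Neither can asphericity. Indeed, let $Z$ be a compact ball quotient of dimension at least three, and let $X\subset Z$ be a smooth very ample divisor. Then $\pi_1(X)=\pi_1(Z)$ is hyperbolic, and $X$ even has negative holomorphic bisectional curvature. Since $\Omega^1_Z$ is ample, we have $H^0(X,T_Z|_X)=0$, so the map $H^0(X,N_{X/Z})\to H^1(X,T_X)$ is injective. Moving $X$ in its linear system therefore gives a family which is not locally trivial, and $X$ is not rigid by the Fischer-Grauert theorem.
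\end{remark}

\begin{remark}
Our argument compares complex structures which lie in one family over a reduced base. It does not show that $H^1(X,T_X)=0$. It also leaves open the global form of Yau's problem, that is, whether two homotopy equivalent negatively curved K\"ahler manifolds must be biholomorphic or conjugate biholomorphic. By Corollary B, such a homotopy type contains at most countably many compact K\"ahler manifolds, and only finitely many in complex dimension at most three.
\end{remark}

\begin{thebibliography}{ABR92}

\bibitem[AD23]{AD23} M. Albanese, L. F. Di Cerbo. Aspherical $4$-manifolds, complex structures, and Einstein metrics. \textit{arXiv preprint} (2023).

\bibitem[ABR92]{ABR92} D. Arapura, P. Bressler, M. Ramachandran. On the fundamental group of a compact K\"ahler manifold. \textit{Duke Math. J. 68} (1992), 477--488.

\bibitem[Aub76]{Aub76} T. Aubin. \'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes. \textit{C. R. Acad. Sci. Paris 283} (1976), A119--A121.

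\bibitem[BF95]{BF95} M. Bestvina, M. Feighn. Stable actions of groups on real trees. \textit{Invent. Math. 121} (1995), 287--321.

\bibitem[B\l o93]{Blo93} Z. B\l ocki. Estimates for the complex Monge-Amp\`ere operator. \textit{Bull. Polish Acad. Sci. Math. 41} (1993), 151--157.

\bibitem[BH99]{BH99} M. R. Bridson, A. Haefliger. Metric spaces of non-positive curvature. \textit{Grundlehren Math. Wiss. 319}, Springer, 1999.

\bibitem[CV60]{CV60} E. Calabi, E. Vesentini. On compact, locally symmetric K\"ahler manifolds. \textit{Ann. of Math. 71} (1960), 472--507.

\bibitem[Cam94]{Cam94} F. Campana. Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes. \textit{Bull. Soc. Math. France 122} (1994), 255--284.

\bibitem[CY18]{CY18} B.-L. Chen, X. Yang. Compact K\"ahler manifolds homotopic to negatively curved Riemannian manifolds. \textit{Math. Ann. 370} (2018), 1477--1489.

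\bibitem[CY80]{CY80} S.-Y. Cheng, S.-T. Yau. On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation. \textit{Comm. Pure Appl. Math. 33} (1980), 507--544.

\bibitem[Chi16]{Chi16} I. Chiose. The K\"ahler rank of compact complex manifolds. \textit{J. Geom. Anal. 26} (2016), 603--615.

\bibitem[Del71]{Del71} P. Deligne. Th\'eorie de Hodge, II. \textit{Publ. Math. IH\'ES 40} (1971), 5--57.

\bibitem[Dem93]{Dem93} J.-P. Demailly. A numerical criterion for very ample line bundles. \textit{J. Differential Geom. 37} (1993), 323--374.

\bibitem[DW24]{DW24} Y. Deng, B. Wang. $L^2$-vanishing theorem and a conjecture of Koll\'ar. \textit{arXiv:2409.11399} (2024).

\bibitem[Gro89]{Gro89} M. Gromov. Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne. \textit{C. R. Acad. Sci. Paris S\'er. I Math. 308} (1989), 67--70.

\bibitem[Gro91]{Gro91} M. Gromov. K\"ahler hyperbolicity and $L_2$-Hodge theory. \textit{J. Differential Geom. 33} (1991), 263--292.

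\bibitem[Kol93]{Kol93} J. Koll\'ar. Shafarevich maps and plurigenera of algebraic varieties. \textit{Invent. Math. 113} (1993), 177--215.

\bibitem[KM83]{KM83} J. Koll\'ar, T. Matsusaka. Riemann-Roch type inequalities. \textit{Amer. J. Math. 105} (1983), 229--252.

\bibitem[LW90]{LW90} A. Libgober, J. Wood. Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types. \textit{J. Differential Geom. 32} (1990), 139--154.

\bibitem[Mum61]{Mum61} D. Mumford. The topology of normal singularities of an algebraic surface and a criterion for simplicity. \textit{Publ. Math. IH\'ES 9} (1961), 5--22.

\bibitem[Pau91]{Pau91} F. Paulin. Outer automorphisms of hyperbolic groups and small actions on $\mathbb{R}$-trees. \textit{Arboreal group theory}, 331--343, Math. Sci. Res. Inst. Publ. 19, Springer, 1991.

\bibitem[Siu80]{Siu80} Y.-T. Siu. The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds. \textit{Ann. of Math. 112} (1980), 73--111.

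\bibitem[Vie95]{Vie95} E. Viehweg. Quasi-projective moduli for polarized manifolds. \textit{Ergeb. Math. Grenzgeb. (3) 30}, Springer, 1995.

\bibitem[Yau77]{Yau77} S.-T. Yau. Calabi's conjecture and some new results in algebraic geometry. \textit{Proc. Nat. Acad. Sci. U.S.A. 74} (1977), 1798--1799.

\bibitem[Yau78]{Yau78} S.-T. Yau. On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I. \textit{Comm. Pure Appl. Math. 31} (1978), 339--411.

\bibitem[Yau82]{Yau82} S.-T. Yau. Problem section. \textit{Seminar on Differential Geometry}, 669--706, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982.

\bibitem[Zhe95]{Zhe95} F. Zheng. First Pontrjagin form, rigidity and strong rigidity of nonpositively curved K\"ahler surface of general type. \textit{Math. Z. 220} (1995), 159--169.

\end{thebibliography}

\end{document}
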